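\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[White Noise and the Miura Map]{White Noise and the Miura Map:\\ the mKdV Flow on the Line and on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the flow of the defocusing modified Korteweg-de Vries equation for white noise initial data, on the line and on the circle, and prove that it preserves white noise. These data lie just below the scaling-critical regularity $H^{-1/2}$. The flow is the limit in probability of solutions of the renormalized equation whose data are a regularization of the noise. It is a one-parameter group, and its trajectories solve a Lagrangian form of the equation which makes sense for the derivative of a continuous function. The proof follows the particles transported by the Lax pair of the Schr\"odinger operator given by the Miura map. As an application we obtain a Korteweg-de Vries evolution of Brox operators.
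\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Main Results}

The defocusing modified Korteweg-de Vries (mKdV) equation
\begin{equation}
v_t+v_{xxx}=6v^2v_x \label{mkdv}
\end{equation}
for a real-valued function $v$ is tied to Schr\"odinger operators by the Miura map
\[
B(v)=v'+v^2 .
\]
If $v$ is a smooth solution, then $q=B(v)$ solves the KdV equation $q_t+q_{xxx}=6qq_x$, and $-\partial_x^2+q\ge0$. Kappeler, Perry, Shubin and Topalov \cite{KPST} showed that every nonnegative Schr\"odinger operator with potential in $H^{-1}_{\rm loc}(\R)$ comes from some $v\in L^2_{\rm loc}(\R)$, and they used the Miura map to construct rough solutions of KdV. Here we consider data $v$ which are half a derivative rougher and do not decay.

Equation \eqref{mkdv} is Hamiltonian and conserves $\int v^2$. One therefore expects that white noise, formally $\exp(-\frac12\int v^2)\,dv$, is an invariant measure. For KdV this is a theorem, on the circle \cite{QV,Oh} and on the line \cite{KMV}. For mKdV the question is discussed in \cite{OQV}, and to our knowledge it has remained open in both settings. The obstacle is to construct the dynamics. White noise belongs to $H^\sigma_{\rm loc}$ only for $\sigma<-1/2$, the exponent $-1/2$ is critical for the scaling of \eqref{mkdv}, and the available well-posedness theorems \cite{KT,KM,HKV} stop short of it. The aim of this paper is to construct this dynamics and to prove the invariance.

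Let $\T_L=\R/L\mathbb Z$, and write $\av f$ for the mean of a periodic function. As usual below $L^2$, we pass to a frame moving with speed proportional to the conserved quantity $\av{v^2}$. In this frame \eqref{mkdv} becomes
\begin{equation}
v_t+v_{xxx}=6\left(v^2-\av{v^2}\right)v_x . \label{rmkdv}
\end{equation}
By \cite{KT}, the solution map on smooth periodic data extends to a continuous map from $L^2(\T_L)$ to $C(\R;L^2(\T_L))$.

Let $\xi$ be white noise on $\R$, that is, the derivative of a two-sided Brownian motion. Let $\xi^L$ be the white noise on $\T_L$ obtained by repeating the restriction of $\xi$ to $[-L/2,L/2)$. For $\eps>0$ let $v^\eps$ be the solution of \eqref{rmkdv} with
\begin{equation}
v^\eps(0)=(1-\eps^2\partial_x^2)^{-1/2}\xi^{L}\in L^2(\T_L). \label{data}
\end{equation}
We let $\eps\to0$ in one of two ways.
\begin{itemize}
\item \emph{The circle:} $L>0$ is fixed. We put $\xi_*=\xi^L$.
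\item \emph{The line:} $L=L(\eps)\to\infty$ and $\eps L^3\to0$. We put $\xi_*=\xi$.
\end{itemize}

\begin{theorem}
\label{thm.main}On the circle and on the line the following statements hold.
\newline(i) For every $\sigma<-1/2$, the solutions $v^\eps$ converge in probability in $C(\R;H^\sigma_{\rm loc}(\R))$ to a process $v$ with $v(0)=\xi_*$. On the line, $v$ does not depend on the choice of $L(\eps)$.
\newline(ii) For every $t\in\R$, $v(t)$ is a white noise.
\newline(iii) The measurable maps $\Phi(t):\xi_*\mapsto v(t)$ satisfy $\Phi(t+t')=\Phi(t)\circ\Phi(t')$ almost surely, for all $t,t'\in\R$.
\end{theorem}

By scaling, the theorem covers white noise of any variance. By the Cameron-Martin theorem, (i) also holds with $\xi+f$ in place of $\xi$, for any $f\in L^2(\R)$.

Next we identify the equation solved by the limit. The products $v^2$ and $v^3$ have no meaning for white noise. However, two preimages of $B(v)+z^2$ under the Miura map can still be defined. They are $v\pm ze^{u_{\pm z}}$, where $u_z$ is the solution of moderate growth of
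\begin{equation}
u_z'=-2z\sinh u_z-2v \label{ric}
\end{equation}
(see Lemma \ref{lem.ric}). Their difference
\[
\rho_z=z\left(e^{u_z}+e^{u_{-z}}\right)
\]
is a positive continuous function. We write $2\lambda_z$ for its spatial mean.

\begin{theorem}
\label{thm.eq}The process $v$ has a primitive $W$, $W_x=v$, which is continuous on $\R^2$ and has the following property. For each $z\ge2$ there is a continuous random path $X_z$ with $X_z(0)=0$ such that, with $F_z(t,x)=\int_{X_z(t)}^x\rho_z(t,y)\,dy$, almost surely
\begin{equation}
\frac{d}{dt}\int\varphi(F_z)\,e^{-2W}dx=-4z^2\int\varphi'(F_z)\,\rho_z\,e^{-2W}dx\quad\text{for all }\varphi\in C_0^\infty(\R). \label{lag}
\end{equation}
Moreover, for each $t$, $X_z(t)-4\lambda_z^2t\to0$ in probability as $z\to\infty$.
\end{theorem}

For smooth functions, \eqref{lag} is the mKdV equation in an unspecified moving frame (Remark \ref{rem.eq}). For smooth periodic functions, the last condition of the theorem selects the frame of \eqref{rmkdv} (Lemma \ref{lem.anchor}).

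As an application, consider $q^\eps=B(v^\eps)-\av{(v^\eps)^2}$. It solves the KdV equation itself, with no renormalization, as a limit of smooth solutions in $C(\R;H^{-1}(\T_L))$. The limit of the associated Schr\"odinger operators is the operator
\[
\mathcal L_W=-e^{-W}\partial_x\,e^{2W}\partial_x\,e^{-W},
\]
which for Brownian $W$ is conjugate, up to normalization, to the generator of Brox's diffusion \cite{Br}.

\begin{corollary}
\label{cor.kdv}For $z\ge2$, the Green's function of $-\partial_x^2+q^\eps(t)+\av{(v^\eps)^2}+z^2$ on $L^2(\R)$ converges in probability, locally uniformly in $(t,x,y)$, to that of $\mathcal L_{W(t)}+z^2$. The law of $\mathcal L_{W(t)}$ is independent of $t$. On the circle, so is its Floquet discriminant, almost surely.
\end{corollary}

The proof rests on the fact that each density $\rho_z$ is transported by a velocity field. These fields diverge as $\eps\to0$, but any two of them differ by a constant. We call a particle carried by the field with parameter $z$ a \emph{marker}. Seen from a marker, the mKdV flow is close to one of the commuting flows of Killip and Vi\c{s}an, which is a Lipschitz ODE for the primitive $W$ (Section \ref{sec.conv}). It remains to locate the marker. We compare the markers with parameters $z,2z,4z,\dots$ and show that $X_z(t)$ is close to $4\lambda_z^2t$ for large $z$, uniformly in $\eps$ and $L$ (Section \ref{sec.marker}). The errors can be summed because of a cancellation at fourth order in $v$ (Proposition \ref{prop.cancel}).

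The regularization \eqref{data} is chosen because its law is close to a Gibbs measure. We do not treat other mollifiers or the focusing equation, and we do not claim uniqueness among all solutions of \eqref{lag}. Earlier work, and the ideas that we take from it, are discussed in Appendix \ref{app.work}.

\section{Preliminaries}

\subsection{A Riccati Equation}

Let $\cX$ be the Banach space of continuous real functions $W$ with $e^{-|x|}W(x)\to0$ as $|x|\to\infty$, normed by $\sup e^{-|x|}|W(x)|$. If $v=W'$ with $W\in\cX$, equation \eqref{ric} means that $\alpha=u_z+2W$ is $C^1$ and
\[
\alpha'=-2z\sinh(\alpha-2W).
\]

\begin{lemma}
\label{lem.ric}For $W\in\cX$ and real $z$ with $|z|\ge1$, equation \eqref{ric} has a unique solution $u_z\in\cX$. It depends only on $v$, commutes with translations, and is odd in $v$. If $\delta$ denotes the difference between two choices of $W$, then
\[
\|\delta u_z\|_{\cX}\le6\|\delta W\|_{\cX},\qquad\|\delta u_z\|_{L^\infty}\le4\|\delta W\|_{L^\infty}.
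\]
If both choices of $v$ are in $L^2(\T_L)$ and $z\ge1$, then
\begin{equation}
|\delta u_{\pm z}(x)|\le2\int_0^\infty e^{-2zy}\,|\delta v(x\mp y)|\,dy. \label{lip}
\end{equation}
\end{lemma}

\begin{proof}
By reflection we may assume $z\ge1$. For two solutions, $\delta\alpha'=-c\,(\delta\alpha-2\delta W)$ with a continuous function $c\ge2z$. Hence
\[
\delta\alpha(x)=2\int_{-\infty}^x\delta W(y)\,c(y)\,e^{-\int_y^xc}\,dy.
\]
The kernel is a probability density in $y$ which gives mass at most $e^{-2za}$ to $\{y<x-a\}$. This proves uniqueness and the first two estimates. The third follows from $\delta u_z'=-c\,\delta u_z-2\delta v$. If $W$ has compact support, the solution $\alpha$ which vanishes near $-\infty$ is bounded by $2\sup|W|$. Existence follows by density, and the symmetries follow from uniqueness.
\end{proof}

Let $v\in L^2(\T_L)$, $q=B(v)$ and $z\ge1$. Put
\[
p_{\pm z}=v\pm ze^{u_{\pm z}},\qquad\rho_z=p_z-p_{-z},\qquad D_z=u_z-u_{-z}.
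\]
Equation \eqref{ric} gives $B(p_{\pm z})=q+z^2$, and therefore
\begin{equation}
\rho_z'=-(p_z+p_{-z})\rho_z,\qquad\Big(\log\frac{e^{-2W}}{\rho_z}\Big)'=\rho_z\tanh\frac{D_z}2. \label{rho1}
\end{equation}
It also gives $D_z'=-2z(\sinh u_z+\sinh u_{-z})$, so that
\begin{equation}
\rho_z=z(\cosh u_z+\cosh u_{-z})-\tfrac12D_z'. \label{rho2}
\end{equation}
By \eqref{rho1}, $\av{p_z}=-\av{p_{-z}}$, and by \eqref{ric}, $\av{p_{\pm z}}=\pm z\av{\cosh u_{\pm z}}$. Thus
\begin{equation}
\lambda_z:=\tfrac12\av{\rho_z}=\av{p_z}=z\av{\cosh u_z}=z\av{\cosh u_{-z}}\ge z. \label{lam}
\end{equation}
This is the Floquet exponent of $-\partial_x^2+q$ at energy $-z^2$. It is even in $v$. We set $\lambda_{-z}=-\lambda_z$ and
\[
r_z=\rho_z/(2\lambda_z),\qquad\rho_0=e^{-2W}.
\]

\subsection{Two Commuting Flows}

Let $M=\av{v^2}$ and $\kappa\ge4$, and put
\begin{equation}
b_z=2q-4z^2-6M,\qquad\beta_z=-\frac{8\kappa^5g}{\kappa^2-z^2},\qquad g=\frac1{\rho_\kappa}. \label{vel}
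\end{equation}
We consider two evolution equations for $W$:
\begin{align}
\partial_tW&=b_0v-\tfrac12b_0'=-v''+2v^3-6Mv, \label{tflow}\\
\partial_sW&=\beta_0v-\tfrac12\beta_0'=4\kappa^3\tanh(D_\kappa/2). \label{sflow}
\end{align}
The first is the integrated form of \eqref{rmkdv}. We call the second the \emph{$\kappa$-flow}. By Lemma \ref{lem.ric}, it is a globally Lipschitz ODE on $\cX$. In terms of $v$ it reads
\[
\partial_sv=Y(v):=-4\kappa^4\,\frac{\sinh u_\kappa+\sinh u_{-\kappa}}{\cosh^2(D_\kappa/2)} .
\]
For each integer $k\ge0$, the map $Y:H^k(\T_L)\to H^{k+1}(\T_L)$ is smooth and bounded on bounded sets.

The $\kappa$-flow is Hamiltonian. Indeed, $2p_\kappa g-g'=1$ by \eqref{rho1}. Multiplying the linearized equation $\delta p_\kappa'+2p_\kappa\delta p_\kappa=\delta q$ by $g$ and integrating over $\T_L$, we find
\[
L\,\delta\lambda_\kappa=\int g\,\delta q=\int(2vg-g')\,\delta v=-\int\tanh(D_\kappa/2)\,\delta v .
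\]
So $Y=\partial_x\nabla H_\kappa$ with $H_\kappa=-4\kappa^3L\lambda_\kappa$. Since $H_\kappa$ is translation invariant, the $\kappa$-flow conserves $M$. Hence it preserves each $H^k(\T_L)$.

\begin{lemma}
\label{lem.commute}On smooth periodic $v$, the flows \eqref{tflow} and \eqref{sflow} commute. For $z=0$ and for $1\le z<\kappa$, the form $\rho_z(dx+b_z\,dt+\beta_z\,ds)$ is closed. In particular,
\begin{equation}
\partial_t\rho_z=(b_z\rho_z)',\qquad\partial_s\rho_z=(\beta_z\rho_z)'. \label{transport}
\end{equation}
The first of these equations holds for all $z\ge1$.
\end{lemma}

\begin{proof}
Let $\cJ_zb=2(q+z^2)b'+q'b-\frac12b'''$. If $B(p)=q+z^2$, then
\begin{equation}
(\partial_x+2p)\left(bp-\tfrac12b'\right)'=\cJ_zb. \label{J}
\end{equation}
With $p=v$ this gives $\partial_tq=\cJ_0b_0$ and $\partial_sq=\cJ_0\beta_0$. With $p=p_\kappa$ it gives $\cJ_\kappa g=0$. It follows that $\cJ_zb_z$ and $\cJ_z\beta_z=16\kappa^5g'$ do not depend on $z$. Since $\av{p_{\pm z}}\ne0$, the operator $\partial_x+2p_{\pm z}$ is injective on periodic functions. Hence
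\begin{equation}
\partial_tp_{\pm z}=\left(b_zp_{\pm z}-\tfrac12b_z'\right)', \label{pt}
\end{equation}
and likewise for $\partial_s$ with $\beta_z$. Subtracting, we get \eqref{transport} for $z\ge1$. For $z=0$ it restates \eqref{tflow} and \eqref{sflow}.

Let $Z_z=\partial_sb_z-\partial_t\beta_z+b_z\beta_z'-\beta_zb_z'$, where $\partial_t$ and $\partial_s$ are the derivatives along the two vector fields. By \eqref{transport}, $\partial_tg=b_\kappa g'-b_\kappa'g$, so
\[
Z_z=32\kappa^5g'+(b_z-b_\kappa)\beta_z'=0 .
\]
The commutator of the vector fields \eqref{tflow} and \eqref{sflow} is $Z_0v-\frac12Z_0'=0$. Apply the $\kappa$-flow to a smooth solution of \eqref{tflow}. The defect in \eqref{tflow} then solves the linearization of \eqref{sflow} and vanishes at $s=0$, so it vanishes for all $s$. Thus the flows commute. Finally, $\partial_s(b_z\rho_z)-\partial_t(\beta_z\rho_z)=Z_z\rho_z=0$.
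\end{proof}

By \eqref{transport}, $\lambda_z$ is conserved. For $z\ge1$, let $F_z(t,s,x)$ be the primitive of the closed form with $F_z(0,0,0)=0$. The \emph{marker} $X_z(t,s;x_0)$ is defined by
\[
F_z\big(t,s,X_z(t,s;x_0)\big)=F_z(0,0,x_0).
\]
It satisfies $\partial_tX_z=-b_z$ and $\partial_sX_z=-\beta_z$. We omit $x_0$ if $x_0=0$. We omit $s$ if $s=0$, and then there is no restriction $z<\kappa$. From \eqref{transport} we obtain
\begin{align}
\partial_t\big[F_\zeta(t,s,X_z(t,s;x_0))\big]&=\big((b_\zeta-b_z)\rho_\zeta\big)(t,s,X_z(t,s;x_0)), \label{cross}\\
\partial_t\int\varphi(F_z)\rho_0\,dx&=\int\varphi'(F_z)(b_z-b_0)\rho_z\rho_0\,dx, \label{weak}
\end{align}
and the same formulas for $\partial_s$ with $\beta$ in place of $b$. Note that $b_\zeta-b_z=-4(\zeta^2-z^2)$.

If $v$ solves \eqref{rmkdv}, so does $-v$. We mark the objects attached to $-v$ with a superscript $-$.

\begin{lemma}
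\label{lem.sign}$F_z^-(t,x)=F_z(t,x)+D_z(t,x)-D_z(0,0)$.
\end{lemma}

\begin{proof}
Let $y=\pm z$, $u=u_y$, $p=v+ye^u$, $p^-=-v+ye^{-u}$ and $b=b_z$. Then $p^--p=u'$ and $b-b^-=4v'$. Subtracting the $x$-derivative of \eqref{tflow} from \eqref{pt}, we get
\[
\partial_tu=b'+bu'-4ye^{-u}v'=\left(b^-p^--\tfrac12(b^-)'\right)-\left(bp-\tfrac12b'\right).
\]
The difference of these identities for $y=z$ and $y=-z$ shows that both derivatives of $F_z^--F_z-D_z$ vanish.
\end{proof}

All these objects extend to data in $L^2(\T_L)$. Indeed, $v(t,s)$ depends continuously on the data, and hence so do $\partial_xF_z$ and $\partial_xW$. The additive constants are governed by
\[
\partial_t\av{F_z-2\lambda_zx}=\av{b_z\rho_z},\qquad\partial_t\log\int\chi\rho_0=-\frac{\int\chi'b_0\rho_0}{\int\chi\rho_0},
\]
where $\chi\ge0$ is a fixed bump function, and by the analogous equations in $s$. The right-hand sides are continuous functions of $v\in L^2(\T_L)$, because $b_z\in H^{-1}_{\rm loc}$ and $\rho_z\in H^1_{\rm loc}$. So $F_z$, $W$ and $X_z$ depend continuously on the data, locally uniformly. Lemma \ref{lem.sign} and the integrated forms of \eqref{cross} and \eqref{weak} pass to the limit.

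\begin{remark}
\label{rem.eq}Conversely, let $W$ and $X_z$ be smooth and satisfy \eqref{lag}, and put $b=\partial_tF_z/\rho_z$. Then $\partial_t\rho_z=(b\rho_z)'$. Since $2p_z=\rho_z-\rho_z'/\rho_z$, this implies \eqref{pt} with $b$ in place of $b_z$, so $\partial_tq=\cJ_zb$ by \eqref{J}. Equation \eqref{lag} says that $\partial_t\rho_0=((b+4z^2)\rho_0)'$, so also $\partial_tq=\cJ_0(b+4z^2)$. Hence $b'=2q'$, and $v_t+v_{xxx}=(6v^2+c(t))v_x$ for some function $c$.
\end{remark}

\subsection{Gibbs Measures}

From now on $L$ is bounded below and $\eps L^3$ is small. Constants may depend on the lower bound for $L$. Let $\gamma$ be the law of \eqref{data}. It is the Gaussian measure with covariance $(1-\eps^2\partial_x^2)^{-1}$, whose kernel satisfies $0\le K(x)\le C\eps^{-1}e^{-|x|/\eps}$ for $|x|\le L/2$. Define
\[
V=\frac{\eps^2}2\int_{\T_L}\big(v^4-6K(0)v^2+3K(0)^2\big)dx,\qquad d\mu=\frac{e^{-V}d\gamma}{\E_\gamma e^{-V}} .
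\]
Both measures are invariant under $v\mapsto-v$ and under the translations $\tau_xv=v(\cdot+x)$. More generally,
\begin{equation}
v\mapsto\tau_{a(v)}v\ \text{ preserves $\mu$ if the functional $a$ is translation invariant.} \label{shift}
\end{equation}
To see this, average over all translations of $\T_L$.

\begin{lemma}
\label{lem.density}$d\mu/d\gamma\to1$ in $L^2(\gamma)$ as $\eps L^3\to0$.
\end{lemma}

\begin{proof}
This is Nelson's argument \cite{Si}. We have $V\ge-C_1L$. Also, $V$ lies in the fourth Wiener chaos and $\E_\gamma V^2=6\eps^4L\int K^4\le C\eps L$. By hypercontractivity, for $0\le a\le C_1L$,
\[
\gamma(V<-a)\le C\exp\big(-c\,a^{1/2}(\eps L)^{-1/4}\big)\le C\exp\big(-c'a\,(\eps L^3)^{-1/4}\big).
\]
So $\E_\gamma e^{-4V}$ is bounded, while $V\to0$ in probability.
\end{proof}

\begin{lemma}
\label{lem.inv}The measure $\mu$ is invariant under \eqref{rmkdv} and under the $\kappa$-flow.
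\end{lemma}

\begin{proof}
Let $H=\frac12\int(v_x^2+v^4)$ be the Hamiltonian of \eqref{mkdv}. The Gibbs measure $\exp(-\frac{\eps^2}{2}\int v^4)\,d\gamma$ is invariant under \eqref{mkdv} on $\T_L$; see \cite{Bo} and also \cite{FKV}. The density of $\mu$ with respect to it is a function of the conserved quantity $M$. With \eqref{shift}, this gives the first assertion.

Since \eqref{mkdv} conserves $H_\kappa$, we have $\int\nabla H\cdot Y=0$ on smooth functions. Let $P_N$ be the projection onto frequencies of modulus at most $N$, and let $\Psi_N(s)$ be the flow of $\partial_sv=P_NY(v_N)$, where $v_N=P_Nv$. It fixes $v-v_N$. On the range of $P_N$ it is Hamiltonian and preserves Lebesgue measure and $\int v_N^2$. Therefore, for bounded continuous $f\ge0$ on $L^2(\T_L)$,
\[
\int f(\Psi_Nv)\,e^{-\eps^2(H(P_N\Psi_Nv)-H(v_N))}e^{-V(v_N)}\,d\gamma=\int f(v)\,e^{-V(v_N)}\,d\gamma .
\]
Along this flow $Y(v_N)$ is bounded in $H^1$. Almost every $v$ lies in $H^{1/3}\subset L^6$, and then
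\[
\partial_sH(v_N)=-2\int v_N^3\,(1-P_N)Y(v_N)=O(N^{-1})
\]
on bounded intervals of $s$. Also, $\Psi_N(s)v$ converges in $L^2$ to the $\kappa$-flow $\Psi(s)v$. Fatou's lemma on the left and dominated convergence on the right give $\int f\circ\Psi(s)\,d\mu\le\int f\,d\mu$. Applying this also to $\sup f-f$, we get equality.
\end{proof}

\section{Estimates at a Fixed Time}
\label{sec.static}

We say that a random variable is $\cO(A)$ if its $L^p$ norm is at most $C_pA$ for every $p<\infty$. The constants are independent of $\eps$, $L$, the spectral parameters and the point $x$. In this section the measure is $\gamma$, and $z\ge1$.

Since $(1-\eps^2\partial_x^2)^{-1/2}$ is a contraction, $\gamma$ inherits two standard Gaussian inequalities \cite{Pi}. First, a functional with Lipschitz constant $A$ on $L^2(\T_L)$ deviates from its mean by more than $aA$ with probability at most $2e^{-a^2/2}$. Second,
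\begin{equation}
\|f-\E f\|_{L^p}\le C_p\big\|\,\|\nabla f\|_{L^2(\T_L)}\big\|_{L^p}. \label{poinc}
\end{equation}

\begin{lemma}
\label{lem.conc}(a) $u_{\pm z}(x)=\cO(z^{-1/2})$ and $e^{|u_{\pm z}(x)|}=\cO(1)$. Hence $(\rho_z/2z)^{\pm1}=1+\cO(z^{-1/2})$ and $\lambda_z=z+\cO(1)$.
\newline(b) Let $U=(u_z,u_{-z},u_{2z},u_{-2z})$, and let $f\in C^1(\R^4)$ satisfy $|\nabla f(U)|\le C|U|^je^{C|U|}$. Then
\[
\av{f(U)}=\E f(U)+\cO(z^{-1-j/2}L^{-1/2}),\qquad\int_0^x\big(f(U)-\av{f(U)}\big)=\cO(z^{-1-j/2}|x|^{1/2}).
\]
(c) $\sup_x|W(x)-W(0)|/(|x|^{1/3}+x^2)=\cO(1)$.
\end{lemma}

\begin{proof}
(a) The variable $u_{\pm z}(x)$ is odd in $v$, so it has mean zero. By \eqref{lip}, its Lipschitz constant is at most $Cz^{-1/2}$.

(b) Let $\phi\in L^2(\T_L)$. By \eqref{lip} and Young's inequality, the gradient of $\int_{\T_L}\phi f(U)$ has norm at most $Cz^{-1}\|\phi\,\nabla f(U)\|_{L^2(\T_L)}$. By (a) and Minkowski's inequality, this is $\cO(z^{-1-j/2}\|\phi\|_{L^2})$. Apply \eqref{poinc} with $\phi=1/L$ for the first estimate. For the second, reduce to $|x|\le L$ by periodicity and take $\phi=\pm\mathbf 1_{[0,x]}-x/L$. This function has mean zero, so the expectation vanishes.

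(c) The increment $W(x)-W(y)$ is Gaussian with variance at most $C(|x-y|+|x-y|^2)$. Apply Kolmogorov's criterion on unit intervals.
\end{proof}

\begin{lemma}
\label{lem.rigid}(a) We have
\[
\Xi_z:=\sup_x\,(1+|x|)^{-3/5}\Big|\int_0^x(r_z-1)\Big|=\cO(z^{-7/5}).
\]
If $\int_0^xr_z=y$, then
\begin{equation}
|x-y|\le C\,\Xi_z(1+|y|)^{3/5}+C\,\Xi_z^{5/2}. \label{invert}
\end{equation}
(b) If $f(x)=\cO(A)$ for all $x$, then $\int\exp\big(-|\int_0^x\rho_z|\big)\,|f|\,\rho_z\,dx=\cO(A)$.
\end{lemma}

\begin{proof}
(a) By \eqref{rho2}, Lemma \ref{lem.conc} with $j=1$, and $\lambda_z\ge z$,
\[
\int_0^x(r_z-1)=\cO\big(z^{-3/2}(1+|x|)^{1/2}\big).
\]
Sum the weighted $p$-th moments over $x\in z^{-2}\mathbb Z$, with $p\ge20$. The supremum over this grid has $L^p$ norm at most $C_pz^{-3/2+2/p}\le C_pz^{-7/5}$. Since $\int_0^xr_z$ increases with $x$, the other points add at most $z^{-2}$, up to a constant factor. Inequality \eqref{invert} follows from $|x-y|\le\Xi_z(1+|y|+|x-y|)^{3/5}$.

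(b) By \eqref{rho2},
\begin{equation}
\Big|\int_0^x\rho_z\Big|\ge2z|x|-\tfrac12|D_z(x)|-\tfrac12|D_z(0)|. \label{proper}
\end{equation}
Now use Lemma \ref{lem.conc}(a) and Minkowski's inequality.
\end{proof}

The next proposition is the cancellation on which the construction depends. Both sides are of size $z^2$, and the right-hand side is a difference of conserved quantities.

\begin{proposition}
\label{prop.cancel}
$\frac32z^2\big(\av{r_zr_{2z}}+\av{r_z^-r_{2z}^-}\big)=\lambda_{2z}^2-\lambda_z^2+\cO(z^{-1/2})$.
\end{proposition}

\begin{proof}
All indices below lie in $\{\pm z,\pm2z\}$. Put $c_{yy'}=\av{u_yu_{y'}}$ and $\sigma_y=c_{yy}$. These are $\cO(z^{-1})$. We first show that
\begin{equation}
\av{u_{y_1}u_{y_2}u_{y_3}u_{y_4}}=c_{y_1y_2}c_{y_3y_4}+c_{y_1y_3}c_{y_2y_4}+c_{y_1y_4}c_{y_2y_3}+\cO(z^{-5/2}). \label{wick}
\end{equation}
By Lemma \ref{lem.conc}(b) with $j=3$ and $j=1$, we may replace all spatial means by expectations. The functions $l_y=-2(2y+\partial_x)^{-1}v$ are jointly Gaussian, and
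\[
u_y-l_y=-2y(2y+\partial_x)^{-1}(\sinh u_y-u_y)=\cO(z^{-3/2}).
\]
So \eqref{wick} follows from Wick's theorem for the $l_y$.

By \eqref{wick} and Taylor's formula, with $S=\sigma_y+\sigma_{y'}+2c_{yy'}$,
\begin{align}
\lambda_y/y=\av{\cosh u_y}&=1+\tfrac12\sigma_y+\tfrac18\sigma_y^2+\cO(z^{-5/2}), \label{cosh}\\
\av{\cosh(u_y+u_{y'})}&=1+\tfrac12S+\tfrac18S^2+\cO(z^{-5/2}). \nonumber
\end{align}
In particular, $\sigma_{-y}=\sigma_y+\cO(z^{-5/2})$. Summing over $y=\pm z$ and $y'=\pm2z$, we get
\begin{equation}
\begin{split}
\tfrac12\big(\av{r_zr_{2z}}+\av{r_z^-r_{2z}^-}\big)&=\frac14\sum\frac{\av{\cosh(u_y+u_{y'})}}{\av{\cosh u_y}\av{\cosh u_{y'}}}\\
&=\frac14\sum\big(1+c_{yy'}+\tfrac12c_{yy'}^2\big)+\cO(z^{-5/2}).
\end{split}\label{sum}
\end{equation}

Next, the derivative of $(u_y-u_{y'})^2$ has mean zero, so \eqref{ric} gives
\[
\av{(u_y-u_{y'})(y\sinh u_y-y'\sinh u_{y'})}=0 .
\]
By \eqref{wick} and \eqref{cosh}, $y\av{u_{y''}\sinh u_y}=\lambda_yc_{yy''}+\cO(z^{-3/2})$. Therefore
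\begin{equation}
(\lambda_y+\lambda_{y'})c_{yy'}=\lambda_y\sigma_y+\lambda_{y'}\sigma_{y'}+\cO(z^{-3/2}). \label{cov}
\end{equation}

Fix $y=z$ or $y=-z$, and let $P=c_{y,2y}$ and $Q=c_{y,-2y}$. Write $\lambda=\lambda_z$, $\tilde\lambda=\lambda_{2z}$, $A=\lambda\sigma_z$, $\tilde A=\tilde\lambda\sigma_{2z}$ and $\Delta=\tilde\lambda^2-\lambda^2$. By \eqref{cov}, up to errors $\cO(z^{-3/2})$,
\[
(\tilde\lambda+\lambda)P=\tilde A+A,\qquad(\tilde\lambda-\lambda)Q=\tilde A-A .
\]
Hence, up to errors $\cO(z^{-1/2})$,
\[
\tfrac12\Delta(P+Q)=\tilde\lambda\tilde A-\lambda A,\qquad\Delta PQ=\tilde A^2-A^2 .
\]
By \eqref{cosh}, $z^2=\lambda^2-\lambda A+\frac12A^2+\cO(z^{-1/2})$, and likewise for $2z$. Subtracting, we get
\[
3z^2=\Delta\big(1-\tfrac12(P+Q)+\tfrac12PQ\big)+\cO(z^{-1/2}).
\]
Multiply this by $1+\frac12(P+Q)+\frac14(P^2+Q^2)$. On the right, the terms of degree one and two in $(P,Q)$ cancel, leaving $\Delta+\cO(z^{-1/2})$. Averaging over $y=\pm z$ and using \eqref{sum} completes the proof.
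\end{proof}

\section{The Motion of the Markers}
\label{sec.marker}

From now on, the symbol $\cO$ refers to initial data with law $\mu$. The times $t$ and $s$ lie in a fixed interval $[-T,T]$, and constants may depend on $T$. The goal of this section is Proposition \ref{prop.marker}. We begin by showing that the estimates of Section \ref{sec.static} hold for the solution as seen from a marker.

\begin{lemma}
\label{lem.palm}Suppose that $f(v)=\cO(A)$ under $\gamma$. Then $f(v(t,s))=\cO(A)$ and $f(\tau_{X_z(t,s)}v(t,s))=\cO(A)$ under $\mu$, uniformly in $z$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemmas \ref{lem.density} and \ref{lem.inv}. The map $x\mapsto X_z(t,s;x)$ commutes with translation by $L$, and it carries $\rho_z(0,0,x)\,dx$ to $\rho_z(t,s,x)\,dx$. Hence, for every functional $h\ge0$,
\[
\int_0^Lh\big(\tau_{X_z(t,s;x)}v(t,s)\big)\rho_z(0,0,x)\,dx=\int_0^Lh\big(\tau_xv(t,s)\big)\rho_z(t,s,x)\,dx .
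\]
Take expectations, and use the invariance of $\mu$ under the flows and under translations. With $R=\rho_z(0,0,0)/2z$ we get
\[
\E\big[R\,h(\tau_{X_z(t,s)}v(t,s))\big]=\E\big[R\,h(v(0,0))\big].
\]
Since $R^{\pm1}=\cO(1)$, the second assertion follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{lemma}
\label{lem.step}For $z\ge1$,
\[
X_{2z}(t)-X_z(t)=12z^2\int_0^t\av{r_zr_{2z}}\,dt'+\cO(z^{-1/20}).
\]
\end{lemma}

\begin{proof}
Put $G_z=F_z/(2\lambda_z)$, so that $\partial_xG_z=r_z$. Let $\theta(t,y)$ be the marker with $G_z(t,\theta(t,y))=y$. Thus $\theta(t,0)=X_z(t)$. We average over a long stretch of markers:
\[
I(t)=\frac1\ell\int_0^\ell\big(G_{2z}(t,\theta(t,y))-y\big)\,dy,\qquad\ell=z^{9/4}.
\]
All estimates below are taken as seen from $X_z(t)$, using Lemma \ref{lem.palm}. Note that $z^{-7/5}\ell^{3/5}=z^{-1/20}$. By \eqref{invert},
\[
d:=\theta(t,\ell)-X_z(t)-\ell=\cO(z^{-1/20}).
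\]
The integrand in $I(t)$ equals $G_{2z}(t,X_z(t))+\int_{X_z(t)}^{\theta(t,y)}(r_{2z}-r_z)\,dx$. So Lemma \ref{lem.rigid}(a), for $z$ and for $2z$, gives
\begin{equation}
I(t)=G_{2z}(t,X_z(t))+\cO(z^{-1/20}). \label{I1}
\end{equation}

By \eqref{cross} and a change of variables,
\[
I'(t)=-\frac{12z^2}\ell\int_{X_z(t)}^{X_z(t)+\ell+d}r_zr_{2z}\,dx .
\]
The part of the integral between $X_z(t)+\ell$ and $X_z(t)+\ell+d$ has modulus at most
\[
(1+d^2)\int\frac{(r_zr_{2z})(X_z(t)+\ell+x)}{1+x^2}\,dx=\cO(1).
\]
The rest is $\ell\av{r_zr_{2z}}+\cO(z^{-1}\ell^{1/2})$, by Lemma \ref{lem.conc}(b) with $f(U)=z^{-2}\rho_z\rho_{2z}$ and $j=0$. Hence
\[
I'(t)=-12z^2\av{r_zr_{2z}}+\cO(z^{-1/8}).
\]
We integrate and use \eqref{I1} at times $0$ and $t$. The result is
\[
G_{2z}(t,X_z(t))=-12z^2\int_0^t\av{r_zr_{2z}}\,dt'+\cO(z^{-1/20})=\cO(z^2).
\]
The left-hand side equals $\int_{X_{2z}(t)}^{X_z(t)}r_{2z}\,dx$. By \eqref{invert}, it is $X_z(t)-X_{2z}(t)+\cO(z^{-1/5})$.
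\end{proof}

The next lemma is deterministic. It is the only place where the coefficient of $\av{v^2}$ in \eqref{rmkdv} matters.

\begin{lemma}
\label{lem.anchor}For fixed $t$ and fixed data in $L^2(\T_L)$, $X_z(t)-4\lambda_z^2t\to0$ as $z\to\infty$.
\end{lemma}

\begin{proof}
The limits below are uniform on the compact set $\{v(t'):|t'|\le|t|\}\subset L^2(\T_L)$. By \eqref{lip}, $\sup|u_{\pm z}|\to0$, and the maps $v\mapsto zu_{\pm z}$ have Lipschitz constant $1$ on $L^2(\T_L)$. For smooth $v$ this gives $\|u_{\pm z}'\|_{L^2}\le z^{-1}\|v'\|_{L^2}$. So $zu_{\pm z}\to\mp v$ in $L^2$ by \eqref{ric}, first for smooth $v$ and then in general. By \eqref{lam} and \eqref{rho1},
\[
4\lambda_z^2=4z^2+4M+o(1),\qquad r_z\to1\text{ in }L^\infty,\qquad r_z'\to0\text{ in }L^2 .
\]
Hence the oscillation of the periodic function $G_z(t,x)-x$ tends to zero. This function vanishes at $(0,0)$, and its mean has time derivative
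\[
\av{b_zr_z}=-4z^2-6M+2\av{v^2r_z}-2\av{vr_z'}=-4\lambda_z^2+o(1).
\]
So $G_z(t,x)=x-4\lambda_z^2t+o(1)$, uniformly in $x$.
\end{proof}

\begin{proposition}
\label{prop.marker}For $z\ge1$, $X_z(t)=4\lambda_z^2t+\cO(z^{-1/20})$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem.sign} and \ref{lem.palm},
\[
\int_{X_z^-(t)}^{X_z(t)}r_z^-\,dx=\frac{D_z(t,X_z(t))-D_z(0,0)}{2\lambda_z}=\cO(z^{-3/2}).
\]
So $X_z(t)-X_z^-(t)=\cO(z^{-7/5})$, by \eqref{invert} for $-v$. Now average Lemma \ref{lem.step} over $v$ and $-v$, and apply Proposition \ref{prop.cancel} at each time $t'$. Since $\lambda_z$ is conserved, we obtain
\[
X_{2z}(t)-4\lambda_{2z}^2t=X_z(t)-4\lambda_z^2t+\cO(z^{-1/20}).
\]
Sum this over $z,2z,4z,\dots$, and use Lemma \ref{lem.anchor} and Fatou's lemma.
\end{proof}

\section{Convergence of the Flows}
\label{sec.conv}

We now compare \eqref{rmkdv} with the $\kappa$-flow and prove Theorems \ref{thm.main} and \ref{thm.eq}. The comparison rests on the following consequence of \eqref{vel} and Lemma \ref{lem.conc}(a). For $0\le z\le\zeta\le\kappa^{1/2}$,
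\begin{equation}
\beta_\zeta-\beta_z=(b_\zeta-b_z)\,m,\qquad m=\frac{2\kappa^5}{(\kappa^2-z^2)(\kappa^2-\zeta^2)\rho_\kappa}=1+\cO(\kappa^{-1/2}). \label{close}
\end{equation}

\begin{lemma}
\label{lem.height}Let $2\le z\le\kappa^{1/2}$ and $h(t,s)=W(t,s,X_z(t,s))$. Then
\begin{align*}
h(t,0)-h(0,0)&=\cO\big(z^{-1/2}+z^3|t|\big),\\
h(t,0)-h(0,t)&=\cO\big(z^{-1/2}+z^3\kappa^{-1/2}\big).
\end{align*}
\end{lemma}

\begin{proof}
Regard $k=\rho_0/\rho_z$ as a function of $y=F_z(t,s,x)$. By \eqref{rho1},
\[
|\partial_y\log k|=|\tanh(D_z/2)|\le\min(1,|D_z|).
\]
Let $\varphi(y)=e^{-2|y|}$, so that $\int\varphi=1$, and put
\[
\Lambda(t,s)=\log\int\varphi(F_z)\rho_0\,dx=\log\int\varphi(y)k(y)\,dy .
\]
Since $e^{-|y|}\le k(y)/k(0)\le e^{|y|}$, we have $\frac23\le e^\Lambda/k(0)\le2$, and
\[
|\Lambda-\log k(0)|\le C\int e^{-|y|}\Big|\log\frac{k(y)}{k(0)}\Big|\,dy\le C\int e^{-|F_z|}|D_z|\,\rho_z\,dx .
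\]
By Lemmas \ref{lem.conc}(a), \ref{lem.rigid}(b) and \ref{lem.palm}, it follows that
\begin{equation}
\Lambda(t,s)=-2h(t,s)-\log2z+\cO(z^{-1/2}). \label{Lam}
\end{equation}
Formula \eqref{weak} applies to this $\varphi$, because $\varphi(F_z)\rho_0$ decays exponentially. Moreover, $|\varphi'(F_z)|\rho_0e^{-\Lambda}\le3e^{-|F_z|}\rho_z$. With \eqref{close} for the pair $0,z$, we get
\begin{align*}
|\partial_t\Lambda|&\le12z^2\int e^{-|F_z|}\rho_z^2\,dx=\cO(z^3),\\
|(\partial_t-\partial_s)\Lambda|&\le12z^2\int e^{-|F_z|}\,|1-m|\,\rho_z^2\,dx=\cO(z^3\kappa^{-1/2}).
\end{align*}
Integrate along the segments from $(0,0)$ and from $(0,t)$ to $(t,0)$, and use \eqref{Lam}.
\end{proof}

The next proposition expresses the solution of \eqref{rmkdv} through the $\kappa$-flow and the conserved quantities.

\begin{proposition}
\label{prop.approx}For $2\le z\le\zeta\le\kappa^{1/2}$,
\begin{align}
W(t,x)&=W\big(0,t,X_z(0,t;x-4\lambda_z^2t)\big)+\cO\big(z^{-1/60}+z^3\kappa^{-1/2}\big), \label{apW}\\
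X_z(t)&=4\lambda_\zeta^2t+\frac{F_\zeta(0,t,X_z(0,t))}{2\lambda_\zeta}+\cO\big(\zeta^{-1/20}+\zeta^2\kappa^{-1/2}\big). \label{apX}
\end{align}
\end{proposition}

\begin{proof}
By Proposition \ref{prop.marker} and Lemma \ref{lem.conc}(c), seen from $X_z(t)$,
\[
W(t,4\lambda_z^2t)=h(t,0)+\cO(z^{-1/60}).
\]
Lemma \ref{lem.height} lets us replace $h(t,0)$ by $h(0,t)$. Apply the resulting estimate to the initial data translated by $x-4\lambda_z^2t$. These have law $\mu$ by \eqref{shift}, and we obtain \eqref{apW}.

By \eqref{cross} and Lemma \ref{lem.palm}, $G_\zeta(t,X_z(t))=\cO(\zeta^2|t|)$. So \eqref{invert} and Proposition \ref{prop.marker} give
\begin{equation}
X_z(t)=4\lambda_\zeta^2t+G_\zeta(t,X_z(t))+\cO(\zeta^{-1/20}). \label{Xz}
\end{equation}
By \eqref{cross} and \eqref{close}, $(\partial_t-\partial_s)\big[F_\zeta(t,s,X_z(t,s))\big]=\cO(\zeta^3\kappa^{-1/2})$. Integrating from $(0,t)$ to $(t,0)$ gives \eqref{apX}.
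\end{proof}

\begin{lemma}
\label{lem.holder}For $|x-x'|\le1$,
\[
W(t,x)-W(t',x')=\cO\big(|t-t'|^{1/240}+|x-x'|^{1/2}\big).
\]
For fixed $z\ge2$, $X_z(t)-X_z(t')=\cO(|t-t'|^{1/80})$, with constants depending on $z$.
\end{lemma}

\begin{proof}
The increments in $x$ are Gaussian under $\gamma$, so Lemma \ref{lem.palm} applies to them. For the increments in $t$, the invariance of $\mu$ and the identity in the proof of Lemma \ref{lem.palm} allow us to take $t'=0$ and $x=0$. We may also assume that $|t|$ is small. Put $\zeta=|t|^{-1/4}$. By \eqref{Xz} and Proposition \ref{prop.marker}, both $X_z(t)$ and $X_\zeta(t)$ are
\[
\cO(\zeta^2|t|+\zeta^{-1/20})=\cO(|t|^{1/80}).
\]
Hence $W(t,0)-W(t,X_\zeta(t))=\cO(|t|^{1/240})$ by Lemma \ref{lem.conc}(c). Finally, $W(t,X_\zeta(t))-W(0,0)=\cO(|t|^{1/8})$ by Lemma \ref{lem.height}.
\end{proof}

We return to the solutions $v^\eps$, which are all defined on the probability space of $\xi$. A superscript $\eps$ marks the objects attached to them, normalized by $W^\eps(0,0)=0$. The data have law $\gamma$. By Lemma \ref{lem.density}, the probabilities of any event under $\gamma$ and under $\mu$ differ by $o(1)$ as $\eps\to0$, uniformly in the event.

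\begin{lemma}
\label{lem.fixed}For fixed $z,\zeta,\kappa,t,x$, the main terms on the right of \eqref{apW} and \eqref{apX}, evaluated on $v^\eps(0)$, converge in probability as $\eps\to0$. On the line, the limits do not depend on the choice of $L(\eps)$.
\end{lemma}

\begin{proof}
Let $W_*$ be the primitive of $\xi_*$ which vanishes at $0$. For each $x$, $W^\eps(0,x)\to W_*(x)$ in mean square. With Kolmogorov's criterion, it follows that $W^\eps(0)\to W_*$ in probability in $\cX$.

On the circle, $\lambda_z^\eps$ then converges by Lemma \ref{lem.ric}. On the line, Lemma \ref{lem.conc}(b) shows that $\lambda_z^\eps-z\,\E\cosh u_z^\eps(0,0)\to0$ in probability. This expectation converges by Lemmas \ref{lem.ric} and \ref{lem.conc}(a). By the ergodic theorem, the limit of $\lambda^\eps_z$ is half the spatial mean of $\rho_z$ for $W_*$.

The $\kappa$-flow is Lipschitz on $\cX$. By Lemma \ref{lem.ric}, $W(0,t,x)$ and
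\[
F_z(0,t,x)=\int_0^x\rho_z(0,t,y)\,dy+\int_0^t(\beta_z\rho_z)(0,s,0)\,ds
\]
depend continuously on the initial value in $\cX$, locally uniformly in $x$. The function $F_z(0,t,\cdot)$ is strictly increasing. To deduce that the markers converge, it remains to check that it maps onto $\R$ when the initial value is $W_*$.

The $\kappa$-flow changes $W$ by a bounded function. By Lemma \ref{lem.ric}, it changes $\rho_z$ by a factor which is bounded above and below. At time zero, $\rho_z$ is positive, and it is periodic or stationary. So its integrals over both half-lines diverge almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
(i) Take $\kappa=z^8$ in \eqref{apW}. The error is then small for large $z$, uniformly in $\eps$. By Lemma \ref{lem.fixed}, $W^\eps(t,x)$ converges in probability for each $(t,x)$, and the limit does not depend on $L(\eps)$. Lemma \ref{lem.holder} is uniform in $x$, so Kolmogorov's criterion shows that $W^\eps$ is tight in $C([-T,T];\cX)$ along any sequence $\eps\to0$. Hence $W^\eps$ converges in probability in this space to a process $W$. We put $v=W_x$.

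Let $\chi\in C_0^\infty(\R)$. Under $\mu$, we have $\|\chi v^\eps(t)\|_{H^{\sigma'}}=\cO(1)$ for every $\sigma'<-1/2$. By Lemma \ref{lem.holder}, $\|\chi(v^\eps(t)-v^\eps(t'))\|_{H^{-1}}=\cO(|t-t'|^{1/240})$. Interpolation and Kolmogorov's criterion give tightness of $\chi v^\eps$ in $C([-T,T];H^\sigma)$ for every $\sigma<-1/2$. This proves (i).

(ii) By Lemmas \ref{lem.density} and \ref{lem.inv}, the total variation distance between the laws of $v^\eps(t)$ and $v^\eps(0)$ tends to zero. So $v(t)$ and $\xi_*$ have the same law.

(iii) Let $d$ be a metric on $H^\sigma_{\rm loc}$, and let $\delta>0$. Choose a continuous map $f$ of $H^\sigma_{\rm loc}$ into itself such that $d(\Phi(t)\xi_*,f(\xi_*))<\delta$ with probability greater than $1-\delta$. By (i), the same holds for $d(v^\eps(t),f(v^\eps(0)))$ when $\eps$ is small. By the total variation estimate in (ii), it then holds for $d(v^\eps(t+t'),f(v^\eps(t')))$. Letting $\eps\to0$, we find that $d(v(t+t'),f(v(t')))\le\delta$ with probability at least $1-\delta$. Since $v(t')$ is a white noise, it follows that
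\[
d\big(v(t+t'),\Phi(t)v(t')\big)\le2\delta
\]
with probability at least $1-2\delta$. As $\delta$ is arbitrary, (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.eq}]
Fix $z\ge2$. By \eqref{apX} with $\kappa=\zeta^8$ and Lemma \ref{lem.fixed}, $X_z^\eps(t)$ converges in probability for each $t$. By Lemma \ref{lem.holder}, the convergence is locally uniform in $t$. Call the limit $X_z$. Since $W^\eps\to W$ in $C([-T,T];\cX)$, Lemma \ref{lem.ric} shows that $\rho_z^\eps\to\rho_z$ and $F_z^\eps\to F_z$ in probability, locally uniformly on $\R^2$.

By Lemma \ref{lem.ric},
\[
|u_{\pm z}(t,x)|\le6\sup_y\,e^{-|y|}\,|W(t,x+y)-W(t,x)| .
\]
So Lemma \ref{lem.holder} and Kolmogorov's criterion give, under $\mu$,
\begin{equation}
\sup_{|t|\le T}\sup_x\,(1+|x|)^{-1/2}|u^\eps_{\pm z}(t,x)|=\cO(1). \label{growth}
\end{equation}
By \eqref{proper}, the supports of $\varphi(F_z^\eps(t,\cdot))$ are therefore bounded in probability, uniformly for $|t|\le T$. We can now pass to the limit in the integrated form of \eqref{weak}, which gives \eqref{lag}. The last assertion follows from Proposition \ref{prop.marker} and the convergence of $\lambda_z^\eps$.
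\end{proof}

\section{Application to KdV}

The Miura map takes solutions of \eqref{rmkdv} to solutions of $q_t+q_{xxx}=6(q-M)q_x$. Hence $q-M$ solves KdV, as stated in the introduction.

\begin{proof}[Proof of Corollary \ref{cor.kdv}]
The functions $\psi_\pm=\rho_z^{-1/2}e^{\pm F_z/2}$ satisfy
\[
(e^{-W}\psi_\pm)'=\pm ze^{u_{\pm z}}e^{-W}\psi_\pm,\qquad(\mathcal L_W+z^2)\psi_\pm=0 .
\]
These identities use only the equation for $\alpha=u_{\pm z}+2W$, so they hold for all $W\in\cX$. The Wronskian of $\psi_+$ and $\psi_-$ is one. The quantity in \eqref{growth} is almost surely finite for the limit $W$ as well. Together with \eqref{proper}, this shows that $\psi_\pm$ decays exponentially at $\mp\infty$ and grows exponentially at $\pm\infty$. So, both for $W^\eps(t)$ and for $W(t)$, the Green's function is
\[
\big(\rho_z(t,x)\rho_z(t,y)\big)^{-1/2}\exp\Big(-\frac12\Big|\int_x^y\rho_z(t,x')\,dx'\Big|\Big).
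\]
Since $\mathcal L_{W^\eps}=-\partial_x^2+B(v^\eps)$, the convergence follows from that of $\rho_z^\eps$. The statement about the law is Theorem \ref{thm.main}(ii).

On the circle, the discriminant at energy $-z^2$ is $2\cosh(L\lambda_z)$. Each $\lambda_z^\eps$ is conserved, hence so is its limit. The discriminant is an entire function of the energy, so it is independent of $t$.
\end{proof}

\appendix

\section{Related Work}
\label{app.work}

\noindent\textit{The Miura map:} The map goes back to \cite{Mi}. Its range and its fibres on $L^2_{\rm loc}(\R)$ are described in \cite{KPST}, where it is shown that the fibre over the potential of a strictly positive operator is an interval. For periodic $v$, the functions $p_{\pm z}$ used here are the end points of the fibre over $B(v)+z^2$.

\smallskip\noindent\textit{The initial value problem for mKdV:}
\newline$\bullet$ On the circle, Kappeler and Topalov \cite{KT} proved global well-posedness in $L^2$. Molinet \cite{Mo} showed that the equation without renormalization is ill-posed below $L^2$. Kappeler and Molnar \cite{KM} proved local well-posedness of \eqref{rmkdv} for data with Fourier coefficients in $\ell^p$, $2<p<\infty$. The Fourier coefficients of white noise are almost surely unbounded.
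\newline$\bullet$ On the line, Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV} proved global well-posedness in $H^\sigma(\R)$ for all $\sigma>-1/2$. For uniqueness questions at low regularity, see \cite{Ou}. For KdV below the $H^{-1}$ scale, see \cite{CCR}.

\smallskip\noindent\textit{Invariant measures:}
\newline$\bullet$ Invariance of the Gibbs measure for mKdV is due to Bourgain \cite{Bo} on the circle, and to Forlano, Killip and Vi\c{s}an \cite{FKV} on the line. Samples of this measure are a full derivative smoother than white noise.
\newline$\bullet$ For KdV, invariance of white noise was proved on the circle by Quastel and Valk\'o \cite{QV} and by Oh \cite{Oh}, and on the line by Killip, Murphy and Vi\c{s}an \cite{KMV}. For that equation, white noise lies a full derivative above the scaling-critical regularity.
\newline$\bullet$ Oh, Quastel and Valk\'o \cite{OQV} showed that white noise on the circle is a weak limit of invariant measures of Gibbs type. This gives evidence for its invariance under mKdV, but it does not produce a flow. Our use of the measures $\mu$ follows their idea.

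\smallskip\noindent\textit{Methods:} The use of commuting flows, and of the difference between two such flows, is due to Killip and Vi\c{s}an \cite{KV}. For mKdV, flows of the type \eqref{sflow} appear in \cite{HKV,FKV}. The transport equations \eqref{transport} are classical consequences of the Lax pair. Lemmas \ref{lem.commute} and \ref{lem.inv} are thus essentially known, and are included for completeness. The change of variable from $x$ to $F_z$ is a reciprocal transformation, of the kind that links KdV to the Harry Dym equation. Lemma \ref{lem.palm} is the standard device of the environment seen from a tagged particle; see \cite{KiV}. Formulas for the mKdV frequencies in terms of the Floquet exponent play a central role in \cite{KM}.

\end{document}
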